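# Irreducible symplectic varieties from principal bundles on abelian surfaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

A projective variety with canonical singularities and trivial canonical class has a finite quasi-étale cover which is a product of an abelian variety, Calabi–Yau varieties and irreducible symplectic varieties [HP, Th. 1.5]. A normal projective variety is *symplectic* if its smooth locus carries a symplectic form $\sigma$ which extends to a resolution. It is *irreducible symplectic* if, moreover, $\sigma$ generates the algebra of reflexive forms on every finite quasi-étale cover. Such a variety is simply connected [GGK, Cor. 13.3].

O'Grady [O1, (1.4)] considered rank-two sheaves with $c_1=0$, $c_2=2$ on a Jacobian surface. He proved that the Albanese fibre of their moduli space has an irreducible symplectic resolution, of dimension $6$ and with $b_2=8$. Its Hodge numbers were found in [MRS]. Yoshioka [Y] and Perego–Rapagnetta [PR1, PR2] treated the other Mukai vectors: in dimension at least $4$ the Albanese fibres are irreducible symplectic, with $b_2=7$. This settles the structure group $SL_n$. For other groups, flat bundles were studied in [BDL] and a compactification was constructed in [Ba]. Physicists expect the instanton moduli spaces to be compact hyperkähler spaces [I]. We extend O'Grady's theorem to every simple, simply connected group.

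Let $G$ be such a complex group, with dual Coxeter number $h$, and let $(A,H)$ be a polarized abelian surface. A $G$-bundle $P$ on $A$ has *charge* $k$ if $c_2(\operatorname{ad}P)=2hk$. Fix $k\ge1$. Let $M^0$ be the moduli space of slope-stable $G$-bundles of charge $k$ whose automorphism group is the centre of $G$. Let $K^0$ be a connected component of a fibre of
$$s\colon M^0\to A,\qquad P\mapsto \textstyle\sum c_2(\operatorname{ad}P).$$

We call $H$ *generic* if small perturbations of $H$ in $NS(A)_{\mathbb R}$ do not change the set of stable bundles of charge $k$. This holds off the walls $\xi^\perp$ with $-c\le\xi^2<0$, where $c$ depends only on $(G,k)$: apply [HL, 4.C] to $\operatorname{ad}P$. For $(SL_2,2)$ it follows from Assumption (1.3) of [O1]. Put
$$\nu:=k-1+\epsilon,\qquad \epsilon:=\begin{cases}0&\text{in types }A_r,\ C_r,\\ 1&\text{in types }B_r\ (r\ge3),\ D_r\ (r\ge4),\ G_2,\\ 2&\text{in types }F_4,\ E_6,\ E_7,\ E_8.\end{cases}\tag{1.1}$$
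If $\nu=0$ then $M^0$ is empty, by the Mukai–Nahm transform [BvB]. Our theorem covers all the other cases.

**(1.2) Theorem.** *Assume that $H$ is generic and $\nu\ge1$.*

1. *$M^0$ is non-empty and irreducible. The manifold $K^0$ is the complement of a closed subset of codimension at least $2$ in an irreducible symplectic variety $K$ of dimension $2hk-2$. A $\mathbb Q$-factorial terminalization $\widetilde K$ of $K$ is irreducible symplectic, and its locally trivial deformation class depends only on $(G,k)$.*
2. *If $G$ is not of type $A$ and $\nu\ge2$, then $K$ is terminal and $b_2(\widetilde K)=6$.*
3. *If $G$ is not of type $A$ or $C$, then $\widetilde K$ is singular.*

For $(SL_2,2)$ the variety $K$ is birational to O'Grady's sixfold. Terminalizations of the varieties of [PR1] have $b_2\ge7$. So the varieties in Item (2) are not deformations of them, even up to birational equivalence. In charge one, the groups $F_4,E_6,E_7,E_8$ give examples of dimensions $16,22,34,58$. The pair $(G_2,1)$ gives a sixfold. It also lies outside the classes of [PR1], whose six-dimensional members all have symplectic resolutions.

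We do not obtain a new smooth example. We leave $b_2(\widetilde K)$ undetermined for $(Sp_{2r},2)$ with $r\ge2$, for $(Spin_N,1)$ and for $(G_2,1)$. We have not compared our varieties with those obtained from finite quotients or relative Prym varieties.

In §2 we construct $K$ and show that it is symplectic. In §§3–5 the surface is a product of elliptic curves, and we study a Lagrangian fibration of $K$ over a weighted projective space. The spectral description of bundles comes from [FMW, DG], and we analyse the fibres with Ngô's methods [Ng]. The use of a Lagrangian fibration to prove that a variety is irreducible symplectic goes back to [PR1, LLX, Sa]. In §6 we pass to arbitrary surfaces, using Verbitsky's twistor paths [V] and a degeneration argument from [KLSV]. The theorem is deduced in §7 from the statements marked with a star.

### Notation

We assume $\nu\ge1$ throughout. Let $R$ be the root system of $G$, of rank $r$, with long roots of square length $2$. Let $W$ be the Weyl group, $\Lambda$ the coroot lattice, and $\mathfrak t=\Lambda\otimes\mathbb C$. A *subsystem* is a subset $R'\subset R$ stable under the reflections in its own elements. These reflections generate $W(R')$.

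## 2. Construction of $K$.

### 2.1. An inequality for root systems

For an irreducible subsystem $R_1$ define $h(R_1)$ by
$$\sum_{\alpha\in R_1}(\alpha,v)^2=2h(R_1)\,(v,v),\qquad v\in\operatorname{span}R_1.\tag{2.1.1}$$
This is the dual Coxeter number of $R_1$ if $R_1$ contains a long root. Otherwise it is that number divided by $2$ or $3$. For any subsystem $R'$, let $h'$ be the largest of $1$ and the numbers $h(R_1)$ attached to its components. Put $z:=r-\operatorname{rk}R'$.

**(2.1.2) Lemma.** *If $R'\ne R$, then $h'k+z\le hk-\nu$.*

*Proof.* The values of $h-r$ are as follows.

| $A_r$, $C_r$ | $B_r$ | $D_r$ | $G_2$ | $F_4$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|---|---|---|
| $1$ | $r-1$ | $r-2$ | $2$ | $5$ | $6$ | $11$ | $22$ |

For a proper irreducible subsystem $R_1$ of rank $r_1$ one reads off
$$h-h(R_1)\ge1,\qquad (h-r)-(h(R_1)-r_1)\ge\epsilon .$$
The extreme cases are $A_{r-1}\subset A_r$, $C_{r-1}\subset C_r$, $D_r\subset B_r$, $D_{r-1}\subset D_r$, $A_2\subset G_2$, $B_4\subset F_4$, and $D_5\subset E_6\subset E_7\subset E_8$. Both inequalities also hold with $(1,0)$ in place of $(h(R_1),r_1)$. Apply them to the pair which realizes $h'$. Since $z\le r-r_1$, we get $k(h-h')-z\ge k-1+\epsilon$. ∎

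### 2.2. The compactification

If $P$ is stable then $H^0(\operatorname{ad}P)=H^2(\operatorname{ad}P)=0$. Hence $M^0$ is a smooth separated algebraic space of pure dimension $2hk$. By the Kobayashi–Hitchin correspondence [LT], it is homeomorphic to the space of charge $k$ instantons with central stabilizer, for the compact form of $G$.

The bundle $\operatorname{ad}P$ is polystable, and it is stable on a dense subset of $M^0$. Indeed, suppose that the holonomy lies in a proper reductive subgroup $L$, and write $\mathfrak g=\mathfrak l\oplus\mathfrak m$. As $\mathfrak g$ is simple, $\mathfrak l$ acts faithfully on $\mathfrak m$. So $\mathfrak m_P$ is not flat, and $h^1(\mathfrak m_P)=c_2(\mathfrak m_P)>0$. Such bundles therefore depend on at most $h^1(\mathfrak l_P)<2hk$ parameters. There are only countably many $L$ up to conjugacy.

Let $U$ be the projective moduli space of slope-semistable sheaves of rank $\dim G$, with trivial determinant and $c_2=2hk$ [HL, 8.2]. A point of $U$ is determined by a polystable bundle and an effective $0$-cycle. The map $\operatorname{ad}\colon M^0\to U$ has injective differential. Let $M$ be the normalization of $U$ in $M^0$. It is normal and projective, and contains $M^0$ as a dense open subset.

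**(2.2.1) Proposition.** *The complement of $M^0$ in $M$ has codimension at least $2\min(\nu,h-1)$.*

*Proof.* Write a point of $M\setminus M^0$ as a limit of bundles with stable adjoint bundle. By Uhlenbeck's theorem, a subsequence of the instantons converges to an ideal instanton $(P_0,Z)\notin M^0$. Here $Z$ is a cycle of degree $j\ge0$, and $P_0$ is polystable of charge $k-j$. The comparison map from the algebraic to the gauge-theoretic compactification is continuous [Li, GSTW]. So our point maps to $(\operatorname{ad}P_0,2hZ)\in U$. Since $M\to U$ is finite, it suffices to count parameters for $(P_0,Z)$.

If $\operatorname{Aut}P_0$ is the centre, then $j\ge1$, and there are $2h(k-j)+2j\le 2hk-2(h-1)$ parameters.

Otherwise, let $S$ be a maximal torus of $\operatorname{Aut}P_0$ if this group is infinite, and the group generated by a non-central automorphism if it is finite. The centralizer $L$ of $S$ in $G$ is connected and reductive of maximal rank, with root system $R'\ne R$. The instanton reduces to an $L$-bundle $Q$ with $h^0(\operatorname{ad}Q)=z$. By (2.1.1) and the Chern–Weil formula for an anti-self-dual connection, $c_2(\operatorname{ad}Q)\le2h'(k-j)$. By Riemann–Roch and (2.1.2), the number of parameters is at most
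$$h^1(\operatorname{ad}Q)+2j\le 2h'(k-j)+2z+2j\le2hk-2\nu.\tag{2.2.2}$$
∎

### 2.3. The symplectic variety $K$

The Killing form and Serre duality give a non-degenerate two-form $\sigma$ on $M^0$. It is Mukai's form for the family of adjoint bundles. Up to a constant, it is therefore the form induced from a two-form $\omega$ on $A$ by the family of cycles $c_2(\operatorname{ad}P)$ [HL, Ch. 10]. Such a form extends to every smooth projective model. By (2.2.1), $M$ is symplectic. In particular it has rational singularities, so $s$ extends to $M$.

Let $K$ be the closure of $K^0$. Translation by $x\in A$ adds $2hk\,x$ to $s$. Hence the stabilizer $\Gamma\subset A$ of $K$ is finite, and the component of $M$ containing $K$ is
$$(K\times A)/\Gamma.\tag{2.3.1}$$

**(2.3.2)\* Proposition.** *$K$ is symplectic of dimension $2hk-2$, and $K\setminus K^0$ has codimension at least $2$. If $\nu\ge2$ and $G\neq SL_2$, this codimension is at least $4$ and $K$ is terminal.*

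*Proof.* Let $\xi$ be a translation vector field. The description of $\sigma$ by cycles shows that $\iota_\xi\sigma$ is a constant multiple of $s^*\iota_\xi\omega$, as in [O1, (2.3.3)]. Thus the two factors in (2.3.1) are orthogonal, and $\sigma|_{K^0}$ is non-degenerate. The codimensions come from (2.2.1). A symplectic variety whose singular locus has codimension at least $4$ is terminal [Na1]. ∎

## 3. An application of Looijenga's theorem.

### 3.1. Bundles on an elliptic curve

Let $E$ be an elliptic curve and $T_E:=E\otimes\Lambda$. We use the following facts from [Lo, La, FM]; see also [D].

- The moduli space of semistable $G$-bundles on $E$ is $T_E/W$.
- The stack $\operatorname{Bun}_G(E)$ carries a line bundle $\mathcal D$ such that $\mathcal D^{2h}$ is the inverse determinant of cohomology of the adjoint bundle. Its pull-back $\mathcal L$ to $T_E$ is ample, and $\mathcal L^{2h}$ is numerically equivalent to $\sum_{\alpha\in R}\alpha^*[0]$.
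- The ring $\bigoplus_d H^0(\mathcal L^d)^W$ is a polynomial ring on generators $\theta_0,\dots,\theta_r$. Their degrees $g_i$ are the comarks of the affine Dynkin diagram, so $\sum g_i=h$. All the $g_i$ equal $1$ exactly in types $A$ and $C$.
- The $\theta_i$ come from sections of $\mathcal D^{g_i}$, whose common zeroes are the unstable bundles.

Let $\mathbb A:=\mathbb C^{r+1}$, with weights $g_i$, and let $\mathcal P:=[(\mathbb A\setminus0)/\mathbb C^*]$. The $\theta_i$ define $\chi\colon\operatorname{Bun}^{ss}_G(E)\to\mathcal P$. Let $\mathcal T$ be the complement of the zero section in $\mathcal L^{-1}$. Then $\theta\colon\mathcal T\to\mathbb A\setminus0$ is the quotient by $W$. For $x\in T_E$ put $R_x:=\{\alpha\in R\mid\alpha(x)=0\}$. The *discriminant* $\Delta\subset\mathbb A$ is the cone over the image of $\{x\mid R_x\neq\emptyset\}$.

**(3.1.1) Lemma.** *On an étale chart of $\mathcal P$ at the image of $x$, the map $\chi$ is the Chevalley map $[\mathfrak l/L]\to\mathfrak t/W(R_x)$. Here $L\subset G$ is connected and reductive of maximal rank, with root system $R_x$.*

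*Proof.* Let $G_x$ be the automorphism group of the polystable bundle $x$. Its identity component is such a group $L$, and $G_x/L=W_x/W(R_x)$. By Luna's theorem the stack is locally $[\mathfrak l/G_x]$, and $\mathcal D$ is given by a character of $G_x$. This character has finite order because $x$ is semistable, so it is trivial on $L$.

It remains to show that it is faithful on $G_x/L$. As $\mathcal T/W$ is smooth, the stabilizer of a point of $\mathcal T$ over $x$ is generated by reflections. Coroots are primitive in $\Lambda$, so $s_\alpha$ fixes $x$ only if $\alpha\in R_x$. Thus this stabilizer is $W(R_x)$. ∎

Call a semistable bundle *regular* if it corresponds to a regular element of $\mathfrak l$. By (3.1.1) and [DG], [Ng, §2], the regular bundles form a gerbe over $\mathcal P$. Its band is a smooth commutative group scheme $J$ with Lie algebra $\Omega^1_{\mathcal P}$. Off $\Delta$, the map $T_E\to\mathcal P$ is a $W$-torsor, and $J$ is the associated form of the torus $\Lambda\otimes\mathbb C^*$.

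The next lemma is needed only for $k=1$. Let $Z\subset\mathbb A$ be the subspace on which the coordinates of weight $1$ vanish.

**(3.1.2) Lemma.** *If $Z\ne0$ then $Z\not\subset\Delta$. In types $F_4$ and $E_r$, the stabilizer in $W$ of a component of $\theta^{-1}(Z\setminus\Delta)$ fixes no non-zero vector of $\mathfrak t$.*

*Proof.* Let $d:=\max g_i$, and let $Z_d\subset Z$ be the fixed space of $\mu_d$. Choose $x$ over $Z_d\setminus0$ with $R_x$ minimal. Suppose that $R_x\ne\emptyset$. Then $\sum_{\alpha\in R_x}\alpha^2$ is a $\mu_d$-invariant function on the chart $\mathfrak t/W(R_x)$, with non-zero differential at the origin. So it does not vanish identically on the fixed locus of $\mu_d$. This contradicts minimality. Hence $Z_d\not\subset\Delta$.

In types $F_4$ and $E_r$ the weight $d$ occurs once, so $Z_d$ is a line. Let $\xi\in\mathcal T$ lie over it, and let $\zeta$ generate $\mu_d$. Then $\zeta\xi=w\xi$ for some $w\in W$, and $w$ preserves the component through $\xi$. Since $\theta$ is étale at $\xi$, the eigenvalues of $w$ on $\mathfrak t$ are the $\zeta^{g_i}$ with $g_i<d$. None of them equals $1$. ∎

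### 3.2. The fibration

Until the end of §5 we take
$$A=E\times F,\qquad H=[0\times F]+d\,[E\times0],\quad d\gg0,\tag{3.2.1}$$
where $E$ has no complex multiplication and is not isogenous to $F$. There are finitely many walls. So $H$ is generic, and stability does not depend on $d\gg0$. Moreover, the sheaves parametrized by $U$ are semistable on the general fibre $E\times y$ [O2, §I].

A bundle $P\in M^0$ gives a map $F\to\operatorname{Bun}_G(E)$. By Grothendieck–Riemann–Roch, the pull-back $N$ of $\mathcal D$ has degree $k$, and $N^{2h}$ is determined by $s(P)$. The $\theta_i$ give a non-zero vector
$$a\in V_N:=\bigoplus_i H^0(F,N^{g_i}),\qquad\dim V_N=hk.$$
Let $B_N$ be the weighted projective space $(V_N\setminus0)/\mathbb C^*$. By inspection of the $g_i$, the action is free in codimension one. As $N$ varies, the $B_N$ form a variety $\mathbf B$ of dimension $hk$. We obtain a map $f\colon M^0\to\mathbf B$.

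**(3.2.2) Proposition.** *The map $f$ extends to a morphism $M\to\mathbf B$. Its fibres in $M^0$ are isotropic, of pure dimension $hk$. Every component of $M$ surjects onto $\mathbf B$.*

*Proof.* A sheaf which is semistable of degree $0$ on the general fibre has a *spectral divisor* in $\widehat E\times F$. It is cut out by the canonical section of the inverse determinant of cohomology along $E$. It is additive in exact sequences, and a skyscraper sheaf contributes a fibre $\widehat E\times y$, up to sign. So the spectral divisor of a semistable sheaf depends only on its point in $U$.

The equation of the spectral divisor of $\operatorname{ad}P$ has coefficients $p_j(a)$. Here the $p_j$ are polynomials of weighted degree $2h$ with no common zero on $\mathbb A\setminus0$. They define a finite morphism from $\mathbf B$ to the space of divisors. By Langton's theorem, an arc in $M$ with generic point in $M^0$ comes, after base change, from a flat family of semistable sheaves. Hence the limit of $f$ along the arc is determined, up to finitely many choices, by the centre of the arc. The closure of the graph of $f$ is thus finite over the normal variety $M$, and $f$ extends.

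Along a fibre of $f$, the Fourier–Mukai transforms of the bundles $\operatorname{ad}P$ along $E$ are sheaves supported on a fixed curve. The transform preserves Mukai's form up to a scalar. For such a family the form vanishes, since the Chern character is supported on the curve and a two-form restricts to zero there. So the fibres in $M^0$ are isotropic, and have dimension at most $hk$. The remaining claims follow from $\dim\mathbf B=hk$. ∎

## 4. Analysis of the fibres of $f$.

### 4.1. Admissible points

Call $a$ *admissible* if $a(y)\ne0$ for all $y\in F$, and $a(y)\notin\Delta$ for general $y$. Then $a$ is a map $F\to\mathcal P$. Let $\mathfrak M_a$ be the stack of its lifts to $\operatorname{Bun}^{ss}_G(E)$. Let $\mathcal J_a$ be the stack of $a^*J$-torsors on $F$. It is smooth of dimension $-\deg a^*\Omega^1_{\mathcal P}=hk$.

**(4.1.1) Lemma.** *The everywhere regular lifts form a non-empty torsor under $\mathcal J_a$, and $P\mapsto(N,a)$ is smooth at them. The other lifts form a substack of dimension less than $hk$.*

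*Proof.* Tori over $\mathbb C(F)$ and over its completions $\mathcal K_y$ have trivial $H^1$ and $H^2$. So the gerbe of regular lifts has a generic section, and this can be glued to local sections at the remaining points. Smoothness follows from $H^2(F,\operatorname{Lie}a^*J)=0$.

Any two lifts are isomorphic at the generic point, and are locally isomorphic outside $a^{-1}\Delta$. With (3.1.1) this gives the product formula of [Ng, §4.15]. Namely, $[\mathfrak M_a/\mathcal J_a]$ is the product, over $y\in a^{-1}\Delta$, of the quotients of affine Springer fibres by the groups $J(\mathcal K_y)/J(\mathcal O_y)$. Each of these groups acts simply transitively on the regular part of its Springer fibre. The complement of the regular part has smaller dimension [KL, §4]. ∎

**(4.1.2) Lemma.** *The non-admissible points form a proper closed subset of $V_N$. It contains a divisor only in the following cases.*

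- (i) *$G=SL_2$, and the divisor consists of those $a$ which have a zero.*
- (ii) *$k=1$, $N=\mathcal O(p)$, and $G$ is $G_2$, $Spin_7$ or $Spin_8$. The divisor is $\{a(p)=0\}$, a coordinate hyperplane of weight $2$.*

*Proof.* The evaluation $\mathrm{ev}_y\colon V_N\to\mathbb A$ is surjective, unless $N=\mathcal O(y)$, in which case its image is $Z$. So having a zero at a point of the first kind is a condition of codimension at least $r$. For $N=\mathcal O(p)$, vanishing at $p$ has codimension $\dim Z$, which is positive since $\nu\geq1$. This gives (i) and (ii).

Suppose that all $a$ in a prime divisor $D$ map $F$ into a component $\Delta_0$ of $\Delta$. Then $D=\mathrm{ev}_y^{-1}\Delta_0$ for general $y$. So $D$ is invariant under translation by the kernels of these maps. The kernels span $\bigoplus_{g_ik\ge2}H^0(N^{g_i})$. For $k\ge2$ this is absurd. For $k=1$ it forces $Z\subset\Delta_0$, contrary to (3.1.2). ∎

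### 4.2. Good points

Let $a$ be admissible, and let $C_a$ be the normalization of $F\times_{\mathcal P}T_E$. Choose a component $C$ of $C_a$, with stabilizer $W_a\subset W$ and maps $\pi\colon C\to F$, $x\colon C\to T_E$. Call $a$ *good* if $\mathfrak t^{W_a}=0$ and $\mathcal J_a$ is connected.

**(4.2.1) Proposition.** *The admissible points which are not good have codimension at least $\nu$. For general $a$, the coarse space of $\mathcal J_a$ is an abelian variety isogenous to the identity component of $(\operatorname{Jac}C_a\otimes\Lambda)^W$.*

*Proof.* Let $S\subset\mathbf B$ be an irreducible variety of admissible points. Near a general point of $S$, the curves $C$ form a smooth family. A tangent vector to $S$ gives a section of the normal sheaf of $(\pi,x)\colon C\to F\times T_E$. The rule $(u,\xi)\mapsto\xi\,d\pi-u\,dx$ turns it into an invariant holomorphic $\mathfrak t$-valued one-form. This form vanishes only if the tangent vector does.

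For $y\in F$, let $c_y$ be the codimension in $\mathfrak t$ of the fixed space of the local monodromy. Computing an Euler characteristic on the genus one curve $F$, we get
$$\dim S\le\dim\big(H^0(K_C)\otimes\mathfrak t\big)^{W_a}=\tfrac12\sum_y c_y+\dim\mathfrak t^{W_a}.\tag{4.2.2}$$

For $c\in C$ let $w_c$ generate the inertia group. By the proof of (3.1.1) it lies in $W(R_{x(c)})$. Suppose that $a$ is not good. We claim that there is a $W_a$-stable subsystem $R'\ne R$ with
$$\dim\mathfrak t^{W_a}\le z,\qquad w_c\in W(R'\cap R_{x(c)})\quad\text{for all }c.\tag{4.2.3}$$

If $\mathfrak t^{W_a}\ne0$, take the roots which vanish on $\mathfrak t^{W_a}$. Then (4.2.3) holds because, in a reflection group, the pointwise stabilizer of a subspace is generated by reflections.

Otherwise $\pi_0(\mathcal J_a)$ has a non-trivial character. This group is a quotient of the coinvariants $\Lambda_{W_a}$ [Ng, §4.10], so the character is a $W_a$-invariant homomorphism $\kappa\colon\Lambda\to\mathbb C^*$. It factors through the component group of each $J(\mathcal K_y)/J(\mathcal O_y)$. Apply [Ng, §3.9] to the group $L$ of (3.1.1). It says that $w_c$ is then a product of reflections $s_\alpha$ with $\alpha\in R_{x(c)}$ and $\kappa(\alpha^\vee)=1$. So we may take $R'=\{\alpha\mid\kappa(\alpha^\vee)=1\}$. This is proper since the coroots generate $\Lambda$. The claim is proved.

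The valuation of a discriminant is at least the codimension of the fixed space of the monodromy: the difference is twice the dimension of an affine Springer fibre [Ng, §3.7]. Apply this to the root systems $R'\cap R_{x(c)}$ and sum over $c$. We obtain
$$\sum_yc_y\le\sum_{\alpha\in R'}Q(\alpha),\qquad Q(\lambda):=\frac{\deg(\lambda\circ x\colon C\to E)}{|W_a|}.$$
Here $Q$ is a positive semidefinite quadratic form on the weight lattice. Since $x^*\mathcal L=\pi^*N$, we have $\sum_{\alpha\in R}Q(\alpha)=2hk$. By (2.1.1), $Q$ has trace $k$, and therefore $\sum_{\alpha\in R'}Q(\alpha)\le2h'k$. Now (4.2.2) and (2.1.2) give
$$\dim S\le h'k+z\le hk-\nu.$$

In particular the general $a$ is good. The natural map from $\mathcal J_a$ onto the identity component of $(\operatorname{Jac}C_a\otimes\Lambda)^W$ [Ng, §4.8] has source of dimension $hk$. Its target has dimension at least $hk$, by (4.2.2) with $S$ open in $\mathbf B$. So it is an isogeny. ∎

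### 4.3. Fibres in codimension at most one

**(4.3.1)\* Proposition.** *$M^0$ is non-empty and irreducible. The general fibre of $f$ is the torsor of regular lifts.*

*Proof.* Let $a$ be good and let $P$ be a lift. Consider a proper parabolic reduction $\mathfrak p\subset\operatorname{ad}P$, with nilradical $\mathfrak n$. Suppose that $\mathfrak n$ has degree $0$ on the geometric generic fibre.

On that fibre $\operatorname{ad}P$ is a sum of line bundles of degree $0$, hence so is $\mathfrak n$. Also $H^0(\operatorname{ad}P)=\mathfrak t$ contains no non-zero nilpotent element. Thus $H^0(\mathfrak n)=H^0(\mathfrak n^*)=0$. Since $\operatorname{ad}P/\mathfrak p=\mathfrak n^*$, it follows that $\mathfrak t\subset H^0(\mathfrak p)$. The sum of the roots in $\mathfrak n$ is then a non-zero $W_a$-invariant vector, which is impossible.

So every nilradical has negative fibre degree, and $P$ is stable for $d\gg0$. The stable locus has pure dimension $2hk$. By (2.2.2) its general member has only central automorphisms. Hence $M^0\neq\emptyset$.

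By (3.2.2) and (4.1.1), the regular lifts are dense in each admissible fibre of $M^0$. So the good fibres of $M^0$ are irreducible. Since every component dominates $\mathbf B$, the space $M^0$ is irreducible. For general $a$, all regular lifts have the same automorphism group, so they all lie in $M^0$. They form a complete variety by (4.2.1), hence the whole fibre. ∎

Put $M_N:=f^{-1}(B_N)$. It is irreducible by (3.2.2) and (4.3.1).

**(4.3.2) Proposition.** *Let $D\subset B_N$ be a prime divisor, other than the one in (4.1.2)(ii). Its pull-back to $M_N$ is reduced. If $\nu\ge2$ and $G\ne SL_2$, the pull-back is also irreducible.*

*Proof.* By (2.2.1) and (3.2.2), each component of the pull-back meets $M^0$ and dominates $D$. If the general $a\in D$ is admissible, each component contains a regular lift, and $f$ is smooth there by (4.1.1). If $\nu\ge2$ and $G\neq SL_2$, the general $a\in D$ is good by (4.1.2) and (4.2.1). This gives irreducibility.

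There remains case (4.1.2)(i). The Fourier–Mukai transform along $E$ of the rank-two bundle is a pure sheaf, with Fitting support $a_0\theta_1-a_1\theta_0=0$. This curve is reduced for general $a\in D$, as one sees by taking $a=(c_0u,c_1u)$ with general $u\in H^0(N)$ and $c_i\in\mathbb C$. On a reduced curve in a surface, line bundles are dense among pure sheaves of rank one, and the support map is smooth at them. Fixing the determinant only splits off a factor $\widehat A$, étale locally. So $f$ is again smooth at a general point of each component. ∎

## 5. Analysis of $K$ for a product of elliptic curves.

The line bundle $N$ is constant on $K$. Write $B=B_N$ and $\Gamma_E:=\Gamma\cap E$. Translations by $E$ preserve the fibres of $f$, and $M_N=(K\times E)/\Gamma_E$. So $f\colon K\to B$ is surjective, and the reducedness statement of (4.3.2) holds for it.

### 5.1. Quasi-étale covers

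**(5.1.1)\* Proposition.** *$K$ is irreducible symplectic.*

*Proof.* Let $K'\to K$ be a connected quasi-étale cover, with Stein factorization $K'\to B'\to B$. By (4.3.2), $B'\to B$ is étale in codimension one, except possibly over the hyperplane $\{u=0\}$ of (4.1.2)(ii).

The smooth locus of $B$ is simply connected. In the exceptional case, $\{u\neq0\}$ is the quotient of an affine space by $\mu_2$. Hence either $B'=B$, or $B'$ is obtained by extracting a square root of $u$. In both cases $B'$ is a weighted projective space.

By [HP, Th. 1.5] we may choose $K'=T\times\prod Y_i$, with $T$ an abelian variety and the $Y_i$ irreducible symplectic. No other factors can occur, since $K'$ is symplectic. As $H^1(\mathcal O_{Y_i})=0$, the pull-back of an ample bundle on $B'$ is an exterior product of semiample bundles. So $K'\to B'$ is a product of fibrations of the factors.

No factor of positive dimension maps to a point, because the fibres of $f$ are isotropic. But $B'$ has Picard number one, so there is just one factor. It is not $T$, since $B'$ is not an abelian variety. Thus $K'$ is irreducible symplectic. Every quasi-étale cover of $K$ is dominated by one of $K'$, and the proposition follows. ∎

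### 5.2. The second cohomology

In this subsection $\nu\ge2$ and $G$ is not of type $A$. Then $B'=B$ above. So the generic fibre $\Phi$ of $K\to B$ is a torsor under an abelian variety.

**(5.2.1) Lemma.** *A numerically trivial line bundle on $\Phi$ is torsion.*

*Proof.* Extend scalars to $\mathbb K=\mathbb C(V_N)$, and let $C_\eta$ be the curve $C_a$ for the generic point $a$. By (4.2.1), the identity component $\Pi$ of $(\operatorname{Jac}C_\eta\otimes\Lambda)^W$ is isogenous to $E\times\operatorname{Pic}^0\Phi$.

Suppose first that $k\ge2$. Then $C_\eta$ is the generic fibre over $V_N$ of
$$\{(a,y,x,\xi)\mid 0\ne\xi\in\mathcal L_x^{-1}\otimes N_y,\ \theta(\xi)=a(y)\}.$$
This variety is an affine bundle over a $\mathbb C^*$-bundle over $F\times T_E$. Hence $\operatorname{Pic}(F\times T_E)\to\operatorname{Pic}C_\eta$ is surjective.

If $k=1$, the same description holds over $F\setminus p$. The cokernel is then generated by the points of $C_\eta$ over $p$. These correspond to the components of $\theta^{-1}(Z\setminus\Delta)$. By (3.1.2), the permutation module which they span does not contain $\mathfrak t$.

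Next, $\operatorname{Pic}(F\times T_E)=\operatorname{Pic}F\oplus\operatorname{Pic}T_E$ and $NS(T_E)_{\mathbb C}\cong\operatorname{Sym}^2\mathfrak t$. The multiplicity of $\mathfrak t$ in $\operatorname{Sym}^2\mathfrak t$ is the number of exponents of $W$ equal to $2$. This is zero outside type $A$. Therefore $\Pi(\mathbb K)_{\mathbb Q}$ is the image of
$$(\operatorname{Pic}^0T_E\otimes\Lambda)^W_{\mathbb Q}=E(\mathbb C)_{\mathbb Q}.$$
This image lies in an abelian subvariety isogenous to $E$. The quotient of $\Pi$ by that subvariety is isogenous to $\operatorname{Pic}^0\Phi$, and has only torsion $\mathbb K$-points. ∎

**(5.2.2)\* Proposition.** *The space $H^2(K^0,\mathbb Q)^{\Gamma_E}$ has dimension $6$, and $\Gamma$ acts trivially on it.*

*Proof.* Let $X\supset K^0$ be a resolution of $K$. By (2.3.2), $H^2(K^0)=IH^2(K)$, which is pure. Hence
$$H^2(K^0,\mathbb Q)=H^2(X,\mathbb Q)/\langle\text{exceptional divisors}\rangle=T(X)\oplus\operatorname{Pic}(K^0)_{\mathbb Q},\tag{5.2.3}$$
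where $T$ denotes the transcendental part.

Since $h^{2,0}(X)=1$, the Hodge structure $T(X)$ is irreducible. The cycle $c_2(\operatorname{ad}P)$ maps $T(A)$ non-trivially to it. So $T(X)\cong T(A)$ has dimension $4$. The group $\Gamma$ fixes $\sigma$, and therefore acts trivially on $T(X)$.

Let $\lambda$ be the class on $K$ of an ample bundle on $M$, and let $\ell$ be the pull-back of an ample class on $B$. These classes are independent and $\Gamma$-invariant. We show that they span $\operatorname{Pic}(K^0)^{\Gamma_E}_{\mathbb Q}$.

Let $q$ be the Beauville–Bogomolov form of the small modification $\widetilde K$, and put $n=hk-1$. The Fujiki relation [BL, §5] shows that $\int_\Phi\alpha^n$ is a fixed non-zero multiple of $q(\alpha,\ell)^n$. Let $\alpha$ be a $\Gamma_E$-invariant class. After subtracting a multiple of $\lambda$, we have $q(\alpha,\ell)=0$. Then $\int_\Phi(\lambda+t\alpha)^n$ is independent of $t$. By the Hodge index theorem, $\alpha|_\Phi$ is numerically trivial.

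By (5.2.1), $\alpha$ is the class of a vertical $\mathbb Q$-divisor, which we may average over $\Gamma_E$. By (4.3.2), $\Gamma_E$ permutes transitively the components over each prime divisor of $B$. Hence $\alpha$ is a multiple of $\ell$. ∎

### 5.3. Singularities

**(5.3.1)\* Proposition.** *If $G$ is not of type $A$ or $C$, then $\widetilde K$ is singular.*

*Proof.* Suppose not. Then $\widetilde K$ is an irreducible symplectic manifold of dimension $2n$. By the proof of (5.1.1), it has a Lagrangian fibration over a well-formed $\mathbb P(w_0,\dots,w_n)$ with some $w_j>1$. This fibration is equidimensional [Ma]. So the pull-back of $\mathcal O(1)$ from the smooth locus extends to a line bundle $L$, and the fibration lifts to a morphism $g$ to the weighted projective stack.

Matsushita's isomorphism $R^ig_*\mathcal O\cong\Omega^i$ holds for proper Kähler Lagrangian fibrations over any complex manifold [Sc]. It is determined by the symplectic form and a Kähler class, so it holds over the stack. By the Euler sequence, $\sum(-1)^i[\Omega^i]$ is the sum of the classes of the structure sheaves of the coordinate points $B\mu_{w_j}$. Therefore
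$$\chi(\widetilde K,L)=\#\{j\mid w_j=1\}<n+1.$$
But $\chi(\widetilde K,L)$ is a polynomial in $q(L)$ with constant term $n+1$, and $q(L)=0$. This is a contradiction. ∎

## 6. Changing the surface.

Now $(A,H)$ is any abelian surface with a generic polarization.

### 6.1. Topology

**(6.1.1)\* Proposition.** *For every orientation-preserving isomorphism of real tori $A\cong E\times F$, there is a translation-equivariant homeomorphism $M^0(A)\cong M^0(E\times F)$. It identifies the groups $\Gamma$, the homotopy types of $K^0$, and the $\Gamma$-modules $H^*(K^0)$.*

*Proof.* A flat metric on the real torus is determined, up to scale, by its positive three-plane $\Sigma\subset H^2(A,\mathbb R)$ of self-dual classes. The instanton space depends only on $\Sigma$. Every oriented two-plane in $\Sigma$ defines a compatible complex structure.

Call a vector *irrational* if no non-zero rational class is orthogonal to it. Suppose that $\Sigma$ and $\Sigma'$ share a two-plane containing an irrational vector. The corresponding complex torus has trivial Néron–Severi group, so stability on it does not depend on the Kähler class. By [LT], the two instanton spaces are equivariantly homeomorphic.

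Consider the three-planes which contain an irrational vector. They are dense, and in each of them the irrational vectors are dense. Two nearby such planes therefore have nearby irrational bases. Replacing one basis vector at a time joins them by three steps of the above kind. The space of positive three-planes is connected, so any two such planes are joined by a chain of these steps.

Finally, a generic $H$ may be replaced by a nearby irrational Kähler class without changing $M^0$. This gives the homeomorphism.

By (5.1.1), $b_1(M^0)=4$ for $E\times F$, and hence for $A$. The fibration $M^0\to A/\Gamma$ has connected fibres, so $H_1(A/\Gamma,\mathbb Z)=H_1(M^0,\mathbb Z)/\text{torsion}$. Thus $\Gamma$ is the cokernel of the map to this group induced by an orbit, and $K^0\times\mathbb R^4$ is the maximal free abelian cover of $M^0$. The last assertion follows. ∎

### 6.2. Holomorphic forms

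**(6.2.1) Lemma** (compare [KLSV]). *Let $\mathcal Y\to S$ be a smooth separated family over a smooth curve, and let $o\in S$. Assume that the geometric generic fibre is birational to a projective variety with canonical singularities and trivial canonical class. Assume that $\mathcal Y_o$ is non-empty and has no uniruled component.*

*Then $\mathcal Y_o$ is connected. After a finite base change, $\mathcal Y$ has a flat projective model $\mathcal X$ near $o$ whose fibres are canonical with torsion canonical class, and such that $\mathcal X_o$ is birational to $\mathcal Y_o$. Resolutions of these fibres have the same numbers $h^{p,0}$.*

*Proof.* Take a semistable projective model after a base change. The components of $\mathcal Y_o$ appear on it, because they are not uniruled. By [HX, Th. 2.12], the minimal model program leads to $\mathcal X$ with $K_{\mathcal X}\sim_{\mathbb Q}0$ near $o$ and $(\mathcal X,\mathcal X_o)$ dlt. Only uniruled divisors are contracted.

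By adjunction, a component of $\mathcal X_o$ is uniruled if it meets another component or is not canonical. So $\mathcal X_o$ is irreducible and canonical. The fibres have rational, hence Du Bois, singularities. Thus their numbers $h^p(\mathcal O)$ are constant, and equal those of their resolutions. ∎

**(6.2.2)\* Proposition.** *$K$ is irreducible symplectic, and $\widetilde K$ is locally trivially deformation equivalent to the corresponding variety for (3.2.1).*

*Proof.* Quasi-étale covers of $K$ correspond to étale covers of $K^0$. Reflexive forms on them are the holomorphic forms on a resolution.

Consider a family of polarized abelian surfaces over a smooth connected curve $S$. Assume that the polarization is generic at $o$ and at the geometric generic point $\eta$. The spaces $M^0$ form a smooth family. By (6.2.1), after a base change so do the spaces $K^0$.

A connected étale cover of $K^0_\eta$ extends, after a further base change, to an étale cover of the family near $o$. This follows from Abhyankar's lemma and purity. By (2.3.2) we may apply (6.2.1). It shows that the resulting cover of $K^0_o$ is connected, and that the two covers have the same numbers $h^{p,0}$.

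We thus obtain a surjection of profinite fundamental groups $\widehat\pi_1(K^0_o)\to\widehat\pi_1(K^0_\eta)$. These groups are topologically finitely generated, and they are isomorphic by (6.1.1). So the surjection is bijective, and every cover of $K^0_o$ arises in this way. Hence $K_o$ is irreducible symplectic if and only if $K_\eta$ is.

Suppose that they are. The fibres of the model $\mathcal X$ of the family $K^0$ are then symplectic varieties. By [Na2], a flat deformation of a projective symplectic variety lifts, after a finite base change, to a locally trivial deformation of its $\mathbb Q$-factorial terminalization. By [BL, Th. 6.16], birational $\mathbb Q$-factorial terminal irreducible symplectic varieties are locally trivially deformation equivalent. So $\widetilde K_o$ has the same deformation class as $\widetilde K_t$ for very general $t\in S$.

It remains to connect $(A,H)$ to (3.2.1). We may take $H$ primitive, of type $(1,d)$. The moduli space of such polarized surfaces is irreducible. So any two of them lie in a family over a curve whose very general member has Picard number one. If $d\gg0$, we are done.

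Otherwise, first move to a surface of Picard number two on which $H^\perp$ is generated by a class $\xi$ with $\xi^2<-c$. Then replace $H$ by the primitive class on the ray of $mH+\xi$, with $m\gg0$. This makes $d$ large and does not change $K^0$. ∎

## 7. Proof of Theorem (1.2).

### 7.1. Proof of Items (1) and (3)

By (4.3.1) and (6.1.1), $M^0$ is non-empty and irreducible. The dimension of $K$ and the codimension of $K\setminus K^0$ are given by (2.3.2). By (5.1.1) and (6.2.2), $K$ is irreducible symplectic, and the deformation class of $\widetilde K$ depends only on $(G,k)$. A quasi-étale cover of $\widetilde K$ is birational to a quasi-étale cover of $K$, so $\widetilde K$ is irreducible symplectic too.

Item (3) follows from (5.3.1), because smoothness is preserved by locally trivial deformations.

### 7.2. Proof that $b_2(\widetilde K)=6$

Assume that $\nu\ge2$ and that $G$ is not of type $A$. By (2.3.2), $K$ is terminal.

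Let $\psi$ be a character of $\Gamma$ which occurs in $H^2(K^0,\mathbb C)$. View $\psi$ as a character of finite order of the lattice $H_1(A/\Gamma,\mathbb Z)$. It factors through a homomorphism from this lattice to $\mathbb Z$. Choose a real two-dimensional subtorus $E_0\subset A$ whose tangent space lies in the kernel of that homomorphism. Then $\psi$ is trivial on $\Gamma\cap E_0$.

Apply (6.1.1) to an isomorphism $A\cong E\times F$ which takes $E_0$ to $E$. The $\psi$-eigenspace is carried into the $\Gamma_E$-invariants. By (5.2.2), $\Gamma$ acts trivially there, so $\psi=1$. Thus $\Gamma$ acts trivially on $H^2(K^0,\mathbb Q)$, and (5.2.2) gives $b_2(K^0)=6$.

Finally, $\widetilde K\to K$ is small, and $\widetilde K$ is $\mathbb Q$-factorial with rational singularities. So $H^2(\widetilde K,\mathbb Q)$ is a complement to the exceptional classes in the second cohomology of a resolution [KM, 12.1.6]. The first equality of (5.2.3) uses only (2.3.2), and holds for every $A$. Hence $b_2(\widetilde K)=b_2(K^0)=6$. ∎
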